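\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\Ad{{\mathbb A}}
\def\Af{{\mathbb A_f}}
\def\Vcal{{\mathcal V}}
\def\Ocal{{\mathcal O}}
\def\Hcal{{\mathcal H}}
\def\Pcal{{\mathcal P}}
\def\Lscr{{\mathscr L}}
\def\Mscr{{\mathscr M}}
\def\Cscr{{\mathscr C}}
\def\Escr{{\mathscr E}}
\def\gf{{\mathfrak g}}
\def\lf{{\mathfrak l}}
\def\mf{{\mathfrak m}}
\def\Zf{{\mathfrak Z}}
\def\dbar{\bar\partial}
\def\eps{\varepsilon}
\def\can{{\mathrm{can}}}
\newcommand\IC{\operatorname{IC}}
\newcommand\Dol{\operatorname{Dol}}
\newcommand\Aut{\operatorname{Aut}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
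\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\title[Coherent intersection cohomology]{$L_2$ Dolbeault cohomology and coherent intersection cohomology of a Shimura variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zucker's conjecture and its Hodge-theoretic refinement describe in algebraic terms the square integrable harmonic forms on a Shimura variety with values in a local system. They do not reach automorphic forms of irregular weight. We prove the analogue for coherent cohomology, in every weight. On the Baily--Borel compactification, the weighted $L_2$ Dolbeault complexes of an automorphic vector bundle with non-integral growth exponents are algebraic and have coherent cohomology. They are truncations, by local Hecke operators, of the direct image of the canonical extension. It follows that the space of all $L_2$ harmonic forms has a rational structure, and that the whole discrete spectrum with $\dbar$-cohomology is stable under Galois conjugation over the reflex field.
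\end{abstract}

\maketitle

\section*{Introduction}

Square integrable automorphic forms enter algebraic geometry through Zucker's conjecture. By theorems of Looijenga \cite{Lo88} and of Saper and Stern \cite{SS}, the $L_2$ harmonic forms on a Shimura variety $X$ with values in a homogeneous local system compute the intersection cohomology of the Baily--Borel compactification $X^*$. Looijenga \cite{Lo25} and Ni \cite{Ni} have recently shown that this identification matches the decomposition by type with Saito's Hodge structure.

These theorems concern representations with regular infinitesimal character. They exclude modular forms of weight one, Siegel forms of genus two and weight two, and all the other nondegenerate limits of discrete series. Such representations do give harmonic $(0,q)$-forms with values in an automorphic vector bundle $\Vcal$, and they have been studied through the canonical and subcanonical extensions of $\Vcal$ to a toroidal compactification. Harris \cite{Ha90} showed that the interior cohomology, the image of $H^q(\Vcal^{\mathrm{sub}})$ in $H^q(\Vcal^\can)$, contains the harmonic cusp forms and is represented by square integrable ones. This was applied to Galois conjugation in \cite{BHR}. Harris and Zucker \cite{HZ} analyzed the cohomology of the boundary, and Su \cite{Su} expressed $H^q(\Vcal^\can)$ in terms of automorphic forms. None of these groups is the space $\Hcal^q(\Vcal)$ of all $L_2$ harmonic forms; the interior cohomology already misses the volume form. To our knowledge no algebraic description of $\Hcal^q(\Vcal)$ has been given for general $\Vcal$. In irregular weight there is no Hodge module to compare with, and the $L_2$ Dolbeault cohomology can have infinite dimension.

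We show that the analogue of Zucker's conjecture nevertheless holds in every weight (Theorem \ref{thm:main}). We construct algebraically two complexes $\IC^+(\Vcal)\to\IC^-(\Vcal)$ on $X^*$, with coherent cohomology and exchanged by Serre duality. They are quasi-isomorphic to the complexes of forms that are slightly better, respectively slightly worse, than square integrable, and
\[
\Hcal^q(\Vcal)\cong\operatorname{Im}\bigl(H^q(X^*,\IC^+(\Vcal))\to H^q(X^*,\IC^-(\Vcal))\bigr).
\]
In regular weight, and in some irregular weights, both complexes agree with the $L_2$ Dolbeault complex itself. The construction works over the field of definition of $\Vcal$. So $\Hcal^q(\Vcal)$ acquires a rational structure, and Galois conjugation permutes the finite parts of the discrete automorphic representations with $\dbar$-cohomology, the residual ones included (Corollary \ref{cor:galois}).

The truncation uses the local Hecke operators of \cite{Lo88} and \cite{LR}, on which \cite{Lo25} also rests. Its shape is modelled on the weighted cohomology of Goresky, Harder and MacPherson \cite{GHM}; see also Morel \cite{Mo}. For local systems, Nair \cite{Na} compared weighted cohomology with the weighted $L_2$-cohomology of Franke \cite{Fr}, and our theorem is also a coherent counterpart of his. The use of the center of the enveloping algebra is inspired by \cite{Fr}, and the root-theoretic step in the regular case is due to Borel and Casselman \cite{BC}. The proof uses neither Zucker's conjecture nor Saito's theory.

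\section{Weighted Dolbeault complexes}

\subsection{Growth conditions}
Let $X$ be a complete K\"ahler manifold of dimension $n$ which is Zariski open and dense in a projective variety $X^*\subset\PP$. Let $\Vcal$ be a hermitian holomorphic vector bundle on $X$. We assume that
\begin{equation}\label{eq:hyp}
\text{the Fubini--Study metric is bounded on $X$ by a multiple of the K\"ahler metric.}
\end{equation}
We are also given smooth functions $h_i\ge1$ on $X$, indexed by a finite set $\Delta$, such that each $d\log h_i$ is bounded.

A \emph{profile} is an element $c$ of $[-\infty,+\infty]^\Delta$; a single number stands for a constant profile. For finite $c$ put $h^c=\prod h_i^{c_i}$. A measurable form $f$ on $U\cap X$, with $U$ open in $X^*$, has \emph{growth $c$} if $h^cf$ is square integrable locally on $U$. In general we require that locally on $U$ there is an $M$ such that this holds for every $N$ when the entries $-\infty$ are replaced by $-M$ and the entries $+\infty$ by $N$.

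Let $\Lscr_c=\Lscr_c(\Vcal)$ be the complex of sheaves on $X^*$ formed by the $\Vcal$-valued $(0,\bullet)$-forms $f$ for which $f$ and $\dbar f$ have growth $c$. It is a complex of $\Ocal_{X^*}$-modules, and its terms are fine by \eqref{eq:hyp}. The $L_2$ Dolbeault complex is $\Lscr_0$, and $\Lscr_c\subset\Lscr_{c'}$ if $c\ge c'$.

For $J\subset\Delta$ let $c[J]$ be obtained from $c$ by replacing the entries indexed by $J$ by $+\infty$. For $I\subset\Delta$ put
\[
Q_I\Lscr_c=\Lscr_c\Big/\sum_{i\in I}\Lscr_{c[i]} .
\]

\begin{lemma}\label{lem:exact}
For $j\notin I$ the sequence $0\to Q_I\Lscr_{c[j]}\to Q_I\Lscr_c\to Q_{I\cup\{j\}}\Lscr_c\to0$ is exact.
\end{lemma}

\begin{proof}
Only injectivity needs an argument. Using the ratios of the $h_k$, choose a partition of unity $(\chi_i)_{i\in I}$ on $X$, with bounded differentials, such that $h_i\le2h_k$ on the support of $\chi_i$ for all $k\in I$. Suppose that $f\in\Lscr_{c[j]}$ equals $\sum_{k\in I}f_k$ with $f_k\in\Lscr_{c[k]}$. Then every $\chi_if_k$ lies in $\Lscr_{c[i]}$. Hence $\chi_if$ lies in $\Lscr_{c[i]}\cap\Lscr_{c[j]}$, which is $\Lscr_{c[\{i,j\}]}$ by the Cauchy--Schwarz inequality. Now sum over $i$.
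\end{proof}

Let $\Box$ be the $\dbar$-Laplacian. Let $\Lscr^\infty_c\subset\Lscr_c$ consist of the forms $f$ with $\Box^kf\in\Lscr_c$ for all $k\ge0$, where $M$ is required to be independent of $k$.

\begin{lemma}\label{lem:reg}
The inclusion $\Lscr_c^\infty\subset\Lscr_c$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $\psi$ be an even Schwartz function on $\RR$ with $\psi(0)=1$ whose Fourier transform has small support. Put $\Psi=\psi(\dbar+\dbar^*)$, and let $A$ be the part of degree $-1$ of the function $(1-\psi(x))/x$ of $\dbar+\dbar^*$. Both commute with $\Box$, the operator $\Psi$ commutes with $\dbar$, and
\[
\dbar A+A\dbar=1-\Psi .
\]
The operators $A$ and $\Box^k\Psi$ are bounded on $L_2$. By finite propagation speed they enlarge supports by at most a distance $\delta$, which we can make as small as we like. As the $\log h_i$ are Lipschitz, these operators are also bounded for every weight $h^c$. Let $U'$ be relatively compact in $U$. By \eqref{eq:hyp}, for small $\delta$ they carry sections over $U$ to sections over $U'$.

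So a closed germ $f$ of $\Lscr_c$ is cohomologous to $\Psi f\in\Lscr^\infty_c$. If $f\in\Lscr^\infty_c$ and $f=\dbar g$ with $g\in\Lscr_c$, then $f=\dbar(Af+\Psi g)$, and $Af+\Psi g\in\Lscr_c^\infty$.
\end{proof}

\subsection{Representation by harmonic forms}
Write $\Hcal^q(\Vcal)$ for the space of square integrable harmonic $(0,q)$-forms, and put $\Vcal'=\Vcal^\vee\otimes\Omega^n_X$.

\begin{observation}\label{obs}
(a) Let $c$ be finite. If $\Lscr_c(\Vcal)$ and $\Lscr_{-c}(\Vcal')$ have coherent cohomology, then $\Lscr_{-c}(\Vcal')[n]$ is the Grothendieck--Serre dual of $\Lscr_c(\Vcal)$.

(b) Let $\eps>0$. Suppose that $\Lscr_{-\eps}$ has coherent cohomology and that all elements of $\Hcal^q(\Vcal)$ have growth $\eps$. Then $\Hcal^q(\Vcal)$ maps isomorphically onto the image of $H^q(X^*,\Lscr_\eps)\to H^q(X^*,\Lscr_{-\eps})$.
\end{observation}

\begin{proof}
For finite $c$ the global sections of $\Lscr_c$ form a Hilbert complex. As $X$ is complete, smooth forms with compact support are dense in it for the graph norm. If its cohomology has finite dimension, then $\dbar$ has closed range.

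(a) Smooth forms on $\PP$ are bounded on $X$ by \eqref{eq:hyp}. So the wedge product is a chain map from $\Lscr_c(\Vcal)\otimes\Lscr_{-c}(\Vcal')[n]$ to the resolution by currents of the dualizing complex of $\PP$. It gives a morphism from $\Lscr_{-c}(\Vcal')[n]$ to the dual of $\Lscr_c(\Vcal)$. After twisting by any $\Ocal(k)$ this morphism is bijective on global cohomology, because the star operator matches the harmonic forms of the two Hilbert complexes. By Serre's theorems its cone vanishes.

(b) A closed form of growth $\eps$ is the sum of a harmonic form and an $L_2$-limit of exact forms. That limit is exact in $\Lscr_{-\eps}$, where the range is closed. This proves surjectivity. If a harmonic form $f$ equals $\dbar g$ with $g\in\Lscr_{-\eps}(X^*)$, we approximate $g$ by forms with compact support. Since $f$ has growth $\eps$, we find $\|f\|^2=\langle g,\dbar^*f\rangle=0$.
\end{proof}

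\subsection{A Dolbeault lemma}
Suppose now that $\Delta$ is a disjoint union of chains $\{1,\dots,r\}$; elements of different chains are incomparable. Let $z_1,\dots,z_n$ be coordinates on the unit polydisc, let $m\le n$, and assign to each $k\le m$ a \emph{type} $\tau(k)\in\Delta$. For $k\le m$ write $z_k=e^{-w_k}$ and $w_k=u_k+\sqrt{-1}\,\theta_k$. For $k>m$ put $w_k=z_k$. Define
\begin{equation}\label{eq:y}
R=1+\sum_{k\le m}u_k,\qquad y_i=1+\sum_{\tau(k)\ge i}u_k,\qquad \eta=\prod_{j\in J}\frac{y_j}{y_{j+1}},
\end{equation}
where $y_{r+1}=1$ and $J\subset\Delta$ is fixed.

Let $\Escr$ be the space of germs at $0$ of functions $f$ on $\{z_1\cdots z_m\ne0\}$ with the following property: for some $M$ and all $N$, the function $|f|^2\eta^NR^{-M}$ is integrable for Lebesgue measure in the $w_k$. Let $\Escr^\bullet$ be the complex of $(0,\bullet)$-forms $f$ such that the coefficients of $f$ and $\dbar f$ with respect to the $d\bar w_k$ lie in $\Escr$. The cases $J=\Delta$ and $J=\emptyset$ of the next lemma are variants of results in \cite{Ha90} and \cite{Su}.

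\begin{lemma}\label{lem:dolbeault}
The complex $\Escr^\bullet$ resolves the ideal of $\Ocal_{\CC^n,0}$ generated by $\prod_{\tau(k)\in J}z_k$.
\end{lemma}

\begin{proof}
If $\tau(k)=i$, then
\[
\frac{\partial\log\eta}{\partial u_k}=\sum_{j\in J,\ j<i}\Bigl(\frac1{y_j}-\frac1{y_{j+1}}\Bigr)+\begin{cases}1/y_i&\text{if }i\in J,\\0&\text{if }i\notin J.\end{cases}
\]
The sum lies between $-1/y_i$ and $0$. So $\eta$ is nondecreasing in $u_k$ if $\tau(k)\in J$, and nonincreasing otherwise. In the first case we also have $\eta\ge R/(R-u_k)$. Finally $\eta$ is bounded by a power of $1+\sum_{\tau(k)\in J}u_k$. These two bounds and the Laurent expansion give the assertion in degree $0$.

We construct a right inverse $S_k$ of $\partial/\partial\bar w_k$ on the elements of $\Escr$ that are supported where $|z_k|$ is small. For $k>m$ we take the Cauchy transform. For $k\le m$ we expand in a Fourier series in $\theta_k$. On the coefficient of $e^{\sqrt{-1}\nu\theta_k}$ we let $S_k$ be
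\[
f\mapsto-2\int_{u_k}^\infty e^{\nu(u_k-u)}f\,du\qquad\text{or}\qquad f\mapsto2\int_{-\infty}^{u_k}e^{\nu(u_k-u)}f\,du .
\]
We use the first formula if $\nu>0$, or if $\nu=0$ and $\tau(k)\in J$, and the second otherwise.

For $\nu\ne0$ the kernel is bounded by $2e^{-|u_k-u|}$, while the weight $\eta^NR^{-M}$ changes by at most a power of $1+|u_k-u|$. So $S_k$ is bounded for each weight, uniformly in $\nu\neq0$. For $\nu=0$, the function $\eta$ takes its least value on the path of integration at $u_k$. The Cauchy--Schwarz inequality then gives in both cases
\[
|S_kf|^2\eta^N\le4R^{M+1}\int_0^\infty|f|^2\eta^{N+M+2}R^{-M}\,du_k ;
\]
in the first case we use $\int_0^\infty\eta^{-M-2}R^M\,du_k\le(R-u_k)^{M+1}$. Multiplying by $R^{-M-3}$ and integrating shows that $S_kf\in\Escr$.

The operator $S_k$ is a convolution in $w_k$. It therefore commutes with mollification, and so preserves differential relations with constant coefficients. Let $f=d\bar w_k\wedge\alpha+\beta$ be closed, where $\alpha$ and $\beta$ do not involve $d\bar w_k$. Let $\chi(z_k)$ be a cutoff function equal to $1$ near $0$. Then
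\[
\dbar S_k(\chi\alpha)=\chi f-S_k\Bigl(\frac{\partial\chi}{\partial\bar w_k}\beta\Bigr).
\]
So $f$ is cohomologous in $\Escr^\bullet$ to a form that involves neither $d\bar w_k$ nor any $d\bar w_l$ absent from $f$. After $n$ such steps a closed form of positive degree has become $0$.
\end{proof}

\section{The case of an automorphic vector bundle}

Let $G$ be the group of a Shimura datum with reflex field $E$, and let $D$ be a component of its hermitian domain. We make the usual assumption that the maximal $\QQ$-split torus $A_G$ in the center of $G$ is also maximal $\RR$-split there. For a neat compact open subgroup $K\subset G(\Af)$, let $X=X_K$ be the Shimura variety with its invariant metric, and let $X^*$ be its Baily--Borel compactification. Condition \eqref{eq:hyp} says that $X$ is hyperbolically embedded in $X^*$, which is a theorem of Borel \cite{Bo72}.

Let $K_\infty\subset G(\RR)$ be the stabilizer of a point of $D$, and let $\mathfrak p^-\subset\gf=\operatorname{Lie}G_\CC$ be the antiholomorphic tangent space. An irreducible algebraic representation $V$ of the complexification of $K_\infty$ defines an automorphic vector bundle $\Vcal$. Functions on $G(\QQ)\backslash G(\Ad)$ will always transform under $A_G(\RR)^\circ$ by the inverse of its character on $V$. We measure their size after multiplying by the positive automorphic character of $G(\Ad)$ that makes them $A_G(\RR)^\circ$-invariant. This gives $\Vcal$ a metric which $G(\Af)$ preserves up to constant factors.

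For a $(\gf,K_\infty)$-module $B$ with this action of $A_G(\RR)^\circ$, we have the complex
\[
\Dol(B)=\bigl(\wedge^\bullet(\mathfrak p^-)^\vee\otimes B\otimes V\bigr)^{K_\infty}.
\]
The functor $\Dol$ is exact, and it takes the smooth functions to the Dolbeault complex of $\Vcal$. By the theorem of Casselman and Osborne \cite{CO},
\begin{equation}\label{eq:CO}
\text{the center $\Zf(\gf)$ of $U(\gf)$ acts on $H^\bullet\Dol(B)$ by a character $\chi_V$,}
\end{equation}
which does not depend on $B$. Its Harish-Chandra parameter $\Lambda$ is $\rho$ plus an algebraic weight. We impose no regularity on $\Lambda$.

We take for $\Delta$ the set of conjugacy classes of maximal proper $\QQ$-parabolic subgroups, and for $h_i$ the height functions of \S\ref{sec:review}. In \S\ref{sec:hecke} we define algebraically, for $c\in(\RR\smallsetminus\ZZ)^\Delta$, a complex $\IC_c(\Vcal)$ of quasi-coherent sheaves on $X^*$. It depends only on the integer parts of the $c_i$. We put $\IC^\pm=\IC_{\pm1/2}$.

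\begin{theorem}\label{thm:main}
Let $\Vcal$ be as above and let $c\in(\RR\smallsetminus\ZZ)^\Delta$.
\begin{enumerate}
\item[(i)] The complex $\IC_c(\Vcal)$ has bounded coherent cohomology. Its analytification is isomorphic to $\Lscr_c(\Vcal)$ in the derived category of $\Ocal_{X^*}$-modules, compatibly with the action of $G(\Af)$ and with change of $c$. Its Grothendieck--Serre dual is $\IC_{-c}(\Vcal')[n]$.
\item[(ii)] The space $\Hcal^q(\Vcal)$ is Hecke equivariantly isomorphic to the image of
\[
H^q(X^*,\IC^+(\Vcal))\to H^q(X^*,\IC^-(\Vcal)).
\]
\item[(iii)] If $\Vcal$ is defined over a number field $k\supset E$, then so are $\IC_c(\Vcal)$ and the Hecke module $\Hcal^q(\Vcal)$. Every $\sigma\in\Aut(\CC/E)$ induces a $\sigma$-linear Hecke equivariant bijection $\Hcal^q(\Vcal)\to\Hcal^q({}^\sigma\Vcal)$.
\item[(iv)] Suppose that $\Lambda$ is regular, or just that it is regular on one real factor of each $\QQ$-simple factor of $G^{\mathrm{ad}}$. Then $\IC^+(\Vcal)\cong\Lscr_0(\Vcal)\cong\IC^-(\Vcal)$.
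\end{enumerate}
\end{theorem}

Here ``$\Vcal$ is defined over $k$'' and ${}^\sigma\Vcal$ refer to the corresponding homogeneous bundle on the compact dual of $D$. Let $m(\pi)$ be the multiplicity of $\pi=\pi_\infty\otimes\pi_f$ in the discrete spectrum, and put $h^q(\pi_\infty,V)=\dim H^q\Dol(\pi_\infty)$.

\begin{corollary}\label{cor:galois}
For every irreducible admissible representation $\pi_f$ of $G(\Af)$, every $V$ and $q$, and every $\sigma\in\Aut(\CC/E)$,
\[
\sum_{\pi_\infty}m(\pi_\infty\otimes\pi_f)\,h^q(\pi_\infty,V)=\sum_{\pi_\infty}m(\pi_\infty\otimes{}^\sigma\pi_f)\,h^q(\pi_\infty,{}^\sigma V).
\]
In particular, let $\pi$ be a discrete automorphic representation with $\dbar$-cohomology. Then the field of rationality of $\pi_f$ is a number field, and each ${}^\sigma\pi_f$ is the finite part of a discrete automorphic representation with $\dbar$-cohomology.
\end{corollary}

\subsection{A short review of cusps and toroidal charts}\label{sec:review}
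We recall the structure theory from \cite{BB} and \cite[Ch.~III]{AMRT}, and the reduction theory from \cite{Bo69} and \cite[I.2]{MW}.

Fix a minimal $\QQ$-parabolic subgroup and a maximal split torus in it. The relative root system of an isotropic $\QQ$-simple factor of $G^{\mathrm{ad}}$ has type $C_r$ or $BC_r$. Number its positive long roots $\gamma_1,\dots,\gamma_r$ so that the simple roots are positive multiples of the $\gamma_i-\gamma_{i+1}$, where $\gamma_{r+1}=0$. This makes $\Delta$ a disjoint union of chains.

For $i\in\Delta$ let $P_i=L_iN_i$ be the standard maximal parabolic subgroup, $D_i$ its boundary component, and $C_i$ its self-dual cone. The cocharacter $a_i=\gamma_1^\vee+\dots+\gamma_i^\vee$ is central in $L_i$. The determinant of $a_i(t)$ on $\operatorname{Lie}N_i$ is $t^{2d_i}$, where $d_i=\dim D-\dim D_i$. For $I\subset\Delta$ put $P_I=\bigcap_{i\in I}P_i$. Its unipotent radical $N_I$ is generated by the $N_i$ with $i\in I$. Let $\Pcal_I$ be the profinite set $P_I(\Af)\backslash G(\Af)$, with base point $o$.

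\subsubsection*{Heights and labels}
Choose a Siegel set in $G(\Ad)$ that maps onto $G(\QQ)\backslash G(\Ad)$. Write $a(g)$ for the split component of one of its points. If two of its points are $G(\QQ)$-equivalent, their split components have bounded ratio. If moreover $a(g)^{\gamma_i-\gamma_{i+1}}$ is large, the equivalence is given by an element of $P_i(\QQ)$.

The first fact and smoothing give functions $h_i\ge1$ on $X$ with
\[
h_i(g)\asymp a(g)^{(\gamma_i-\gamma_{i+1})/2}
\]
on the Siegel set, such that all right derivatives of $\log h_i$ are bounded. Other choices, and translation by an element of $G(\Af)$, change $h_i$ by a bounded factor. By the second fact, the \emph{cusp} $\{h_i>t\}$ lifts canonically to $P_i(\QQ)\backslash G(\Ad)$ for large $t$. The finite component of the lift is a point of $\Pcal_i$, which we call the \emph{label}. Where all $h_i$ with $i\in I$ are large, the labels come from one point of $\Pcal_I$.

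The cusp maps to $Y_i=N_i(\Ad)L_i(\QQ)\backslash G(\Ad)$, on which $a_i(t)\in G(\RR)$, $t>0$, acts by left translation. On $Y_i$ we choose height functions, again written $h_j$, that are comparable to the previous ones on the cusp and satisfy the same bounds on derivatives. We do this so that $a_i(t)$ multiplies $h_i$ by $t$ and fixes the other $h_j$.

The canonical projection $D\to D_i$ induces a map $p_i\colon Y_i\to X^*$. As a function on $G(\Ad)$ it is left invariant under the linear part of $L_i(\RR)^\circ$, which contains the $a_i(t)$. On the cusp,
\begin{equation}\label{eq:retract}
\text{the distance in $X^*$ from $g$ to $p_i(g)$ tends to $0$ uniformly as $h_i(g)\to\infty$.}
\end{equation}
Indeed, the closure of a Siegel set in the bounded realization of $D$ maps continuously to $X^*$. In that closure a convergent sequence with $h_i\to\infty$ and its projection to $D_i$ have the same limit, as one sees on the polydisc attached to the $\gamma_j$.

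A smooth function $\varphi$ on $\PP$, pulled back to $G(\Ad)$, has bounded right derivatives of all orders, by \eqref{eq:hyp} and Cauchy's estimates. The same holds for $\varphi\circ p_i$, which is a limit of left translates of $\varphi$.

\subsubsection*{Toroidal compactifications}
We use the projective admissible cone decompositions $\Sigma$ that are simplicial and are products, over the $\QQ$-simple factors of $G^{\mathrm{ad}}$, of refinements of barycentric subdivisions. The pairs $(K,\Sigma)$ form a directed set on which $G(\Af)$ acts. Let $\pi\colon X^\Sigma\to X^*$ be the toroidal compactification. Locally $X^\Sigma$ is the quotient of a polydisc by a finite diagonal group, with boundary $z_1\cdots z_m=0$. We work on the polydisc and take invariants.

Because of the barycentric subdivision, the generators $v_1,\dots,v_m$ of a cone lie in a chain of rational faces. So after translation by $G(\QQ)$ we have $v_k\in C_{\tau(k)}$ for certain types $\tau(k)\in\Delta$. Let $Z_i$ be the union of the boundary divisors of type $i$, and put $Z_I=\bigcap_{i\in I}Z_i$ and $Z_\emptyset=X^\Sigma$. The label extends to a locally constant function $Z_I\to\Pcal_I/K$.

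Let $\Vcal^\can$ be the canonical extension of $\Vcal$ to $X^\Sigma$. It is compatible with pullback when $(K,\Sigma)$ varies, and with $G(\Af)$. We need two facts about it.
\begin{itemize}
\item[(M)] In a local frame of $\Vcal^\can$, and in the frame $(dw_k)$ of $\Omega^1_X$, the matrix of the metric and its inverse are bounded by a power of $R$ \cite[3.1, 3.4]{Mu}.
\item[(R)] The system of the $X^\Sigma\to X^*$ with its $G(\Af)$-action is defined over $E$, and so is the part of $Z_i$ with a given label \cite[12.3--12.5]{Pi}. The functor taking a homogeneous bundle on the compact dual to the equivariant bundle $\Vcal^\can$ is defined over $E$ (\cite[III.5]{Mi}, \cite[4.2]{Ha89}).
\end{itemize}

\begin{lemma}\label{lem:heights}
Near the center of a toroidal chart we have $h_i^2\asymp y_i/y_{i+1}$, with $y_i$ as in \eqref{eq:y}.
\end{lemma}

\begin{proof}
We may treat the $\QQ$-simple factors separately. Let $s$ be the largest of the $\tau(k)$. After rescaling the $v_k$ and changing the $u_k$ by bounded amounts, a point of the chart is represented by $z=\exp(\sqrt{-1}\sum u_kv_k)z_0$, with $z_0$ in a compact subset of $D$. In the equivariant decomposition $D\cong N_s(\RR)\times C_s\times D_s$ of \cite[III.4]{AMRT}, the point $z$ is obtained from $z_0$ by adding $\sum u_kv_k$ to the second coordinate.

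Put $a=\prod_{j\le s}\gamma_j^\vee(\sqrt{y_j})$. Then $a^{-1}$ contracts $N_s(\RR)$ and acts trivially on $D_s$. There are vectors $e_j$ in the root spaces of the $\gamma_j$ with $e_1+\dots+e_j\in C_j$ for every $j$. For the order defined by $C_s$, an element of $C_j$ lies between two positive multiples of $e_1+\dots+e_j$. So the second coordinate of $z$ lies between fixed positive multiples of $\sum_{j\le s}y_je_j$. That of $a^{-1}z$ then lies between fixed positive multiples of $\sum_{j\le s}e_j$. Thus $a^{-1}z$ stays in a compact subset of $D$. Since $y_1\ge\dots\ge y_s\ge1$, the point $z$ stays in a Siegel set, and its split component is comparable to $a$.
\end{proof}

Let $\Mscr_J$ be the complex on $X^\Sigma$ defined like $\Lscr_{(-\infty)[J]}$, but with the growth condition imposed locally on $X^\Sigma$. As $\pi$ is proper, $\pi_*\Mscr_J=\Lscr_{(-\infty)[J]}$. Put $Q_I\Mscr_J=\Mscr_J/\sum_{i\in I}\Mscr_{J\cup\{i\}}$.

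\begin{proposition}\label{prop:toroidal}
The complex $Q_I\Mscr_\emptyset$ is a fine resolution of $\Vcal^\can|_{Z_I}$. Hence $Q_I\Lscr_{-\infty}=\pi_*Q_I\Mscr_\emptyset$ represents $R\pi_*(\Vcal^\can|_{Z_I})$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:heights}, $\eta\asymp\prod_{j\in J}h_j^2$, and each of $R$ and $\prod_{i\in\Delta} h_i$ is bounded by a power of the other. Together with (M), this identifies the stalks of $\Mscr_J$ with $\Escr^\bullet\otimes\Vcal^\can$. In particular $\Mscr_J$ is fine. By Lemma \ref{lem:dolbeault} it resolves the sections of $\Vcal^\can$ that vanish on $\bigcup_{j\in J}Z_j$. The exact sequences of Lemma \ref{lem:exact} hold for the $Q_I\Mscr_J$, with the same proof. They also hold for the corresponding quotients of monomial ideals. The proposition follows by induction on $|I|$.
\end{proof}

\subsection{Truncation by local Hecke operators}\label{sec:hecke}
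Let $X_\infty^*=\varprojlim_KX_K^*$. We regard it either as a scheme or as a compact space with the direct limit of the analytic structure sheaves. A \emph{Hecke sheaf} is an $\Ocal$-module on $X^*_\infty$, quasi-coherent in the algebraic case, with a compatible smooth action of $G(\Af)$. Direct image to $X_K^*$ followed by $K$-invariants is an exact functor. The limits over $K$ of the $Q_I\Lscr_c$ are complexes of Hecke sheaves, and this functor gives back the complexes at level $K$. We use the same notation for both.

Let $\bar S_i\subset X^*_\infty$ be the closure of $p_i(G(\RR)P_i(\Af))$. It is fixed pointwise by $N_i(\Af)$ and by
\[
T_i=a_i(\tfrac12)\in G(\Af).
\]
This follows from strong approximation for $N_i$, because $N_i(\QQ)$ and $a_i(\frac12)$ act trivially on $D_i$. The $T_i$ are our local Hecke operators.

A Hecke sheaf \emph{of type $I$} is a Hecke sheaf $M$ with an equivariant action of the algebra of locally constant functions on $\Pcal_I$, subject to one condition: for $i\in I$, the fibre $M_o$ at the base point is annihilated by the functions that vanish on $\bar S_i$. As $\Pcal_I$ is homogeneous, $M$ is smoothly induced from the $P_I(\Af)$-equivariant sheaf $M_o$. The condition ensures that $N_I(\Af)$ and the $T_i$ with $i\in I$ act $\Ocal$-linearly on $M_o$. Define
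\[
\Phi_I^cM=\operatorname{Ind}_{P_I(\Af)}^{G(\Af)}\Bigl((M_o)_{N_I(\Af)}\bigl[(T_i-2^l)^{-1}:i\in I,\ l\in\ZZ,\ l<d_i-c_i\bigr]\Bigr).
\]
The localization is equivariant, since $T_i$ is central modulo $N_I(\Af)$.

The functor $\Phi^c_I$ is exact, because $N_I(\Af)$ is a union of compact groups. It commutes with analytification, and there is a natural map $M\to\Phi_I^cM$. A sheaf of type $I$ is also of type $\{i\}$ for $i\in I$. Taking $N_i(\Af)$-coinvariants and inverting $T_i-2^l$ commute with induction from $P_I(\Af)$ to $P_i(\Af)$. So $\Phi_i^c$ preserves type $I$, and $\Phi_I^c$ is the composite of the $\Phi^c_i$ with $i\in I$, in any order.

A \emph{cube} consists of complexes $M_I$ of type $I$, one for each $I\subset\Delta$, and compatible maps $M_I\to M_{I'}$ of complexes of type $I$ for $I\subset I'$. Its \emph{truncation} is the total complex
\[
W_c(M)=\Bigl(M_\emptyset\to\bigoplus_{|I|=1}\Phi_I^cM_I\to\bigoplus_{|I|=2}\Phi_I^cM_I\to\cdots\Bigr).
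\]
It preserves quasi-isomorphisms, and there is a natural map $W_c\to W_{c'}$ for $c\ge c'$.

We apply this to a functorial model of $R\pi_*(\Vcal^\can|_{Z_I})$. A \emph{marked covering} $\mathfrak U$ of the scheme $X^\Sigma$ is a finite partition of its set of points, together with an affine open set containing each part. A refinement has a finer partition and smaller open sets. It determines a unique map of index sets, and hence of \v Cech complexes. The triples $(K,\Sigma,\mathfrak U)$ form a directed set with an action of $G(\Af)$. Put
\[
\Cscr_I=\varinjlim\pi_*\check C^\bullet(\mathfrak U,\Vcal^\can|_{Z_I}).
\]
The functions on $\Pcal_I$ act through the labels, and this makes $\Cscr$ a cube.

\begin{definition}
The \emph{coherent intersection complex} $\IC_c(\Vcal)$ on $X^*_K$ is the complex of $K$-invariants in the direct image of $W_c(\Cscr)$.
\end{definition}

For any profile $b$, the $Q_I\Lscr_b$ also form a cube, which we call $Q\Lscr_b$. A function on $\Pcal_i$ acts through the label, after multiplication by a cutoff function of $h_i$. The cutoff does not matter, since a section of $\Lscr_b$ supported where $h_i$ is bounded lies in $\Lscr_{b[i]}$. It remains to check the condition on the fibre at $o$. A holomorphic function that vanishes on $\bar S_i$ vanishes on the part of $Z_i$ with label $o$. By Lemma \ref{lem:heights}, $h_i^2$ is bounded by a multiple of $1+\sum_{\tau(k)=i}u_k$. So on the cusp with label $o$ the function is locally $O(e^{-\kappa h_i^2})$ for some $\kappa>0$, and it multiplies $\Lscr_b$ into $\Lscr_{b[i]}$ there.

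By Proposition \ref{prop:toroidal} and GAGA for $\pi$, we have quasi-isomorphisms of cubes
\begin{equation}\label{eq:zigzag}
\Cscr_I^{\mathrm{an}}\longrightarrow\varinjlim\pi_*\check C^\bullet(\mathfrak U,Q_I\Mscr_\emptyset)\longleftarrow Q_I\Lscr_{-\infty}.
\end{equation}

\subsection{The eigenvalues of a local Hecke operator}\label{sec:eigen}
Let $B_c$ be the sheaf on $X^*$ of $K_\infty$-finite smooth functions on $G(\QQ)\backslash G(\Ad)/K$ all of whose right derivatives have growth $c$, with a common $M$. It is a sheaf of $(\gf,K_\infty)$-modules, and elliptic estimates on small balls of $D$ show that $\Dol(B_c)=\Lscr_c^\infty$.

Fix $i\in\Delta$ and profiles $c,c'$ with $c'_i<c_i$ and $c_j'=c_j$ for $j\ne i$. Put $F=B_{c'}/B_c$. By Lemma \ref{lem:reg}, the map $\Dol(F)\to\Lscr_{c'}/\Lscr_c$ is a quasi-isomorphism.

Define $B^i_c(U)$ like $B_c(U)$, but using functions on $p_i^{-1}(U)\subset Y_i/K$ and imposing the growth condition on each set $\{h_i>t\}$ with $t>0$. The smooth functions $\varphi$ on $X^*$ act on this sheaf through $\varphi\circ p_i$.

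\begin{lemma}\label{lem:constant}
The constant term along $N_i$ identifies $F$ with $B^i_{c'}/B^i_c$.
\end{lemma}

\begin{proof}
The stalk of $F$ at $x$ depends only on the germs of functions on the sets $U\cap\{h_i>t\}$, as $U$ shrinks to $x$ and $t\to\infty$. By \eqref{eq:retract} we may use instead the sets $p_i^{-1}(U)\cap\{h_i>t\}$. In the cusp these are unions of compact nilmanifolds, the images of the orbits of $N_i(\Ad)$.

For $g$ in the Siegel set, $\operatorname{Ad}(g^{-1})$ has norm $O(h_i^{-1})$ on $\operatorname{Lie}N_i$. Let $f_N$ be the constant term of $f$. By the Poincar\'e inequality, the $L_2$-norm of $f-f_N$ on each nilmanifold is $O(h_i^{-1})$ times that of its first right derivatives. Taking the constant term commutes with right derivatives, so we can iterate. Hence $f-f_N$ and its derivatives have growth $c'[i]$, and $f\equiv f_N$ in $F$. Since $f\mapsto f_N$ preserves growth conditions, the lemma follows.
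\end{proof}

So $\Zf(\lf_i)$ acts on $F$ by left derivatives, and this action commutes with $(\gf,K_\infty)$. It preserves the growth conditions, because on $Y_i$ it is given by right derivatives with bounded coefficients. The right action of $\Zf(\gf)$ factors through the Harish-Chandra homomorphism $\Zf(\gf)\to\Zf(\lf_i)$. Let $H\in\Zf(\lf_i)$ be the derivative of $a_i$, so that $e^{sH}$ is left translation by $a_i(e^s)\in G(\RR)$.

\begin{lemma}\label{lem:flow}
Let $l\in\RR$. The operator $H-l$ is bijective on $F$ if $l<d_i-c_i$ or $l>d_i-c_i'$. It is injective if $l=d_i-c'_i$.
\end{lemma}

\begin{proof}
The flow preserves the fibres of $p_i$. For a finite profile $b$ it satisfies
\[
\|h^be^{sH}f\|=e^{s(d_i-b_i)}\|h^bf\| ,
\]
where the norms are taken over corresponding subsets of $Y_i$.

Let $l<d_i-c_i$. We may represent $F$ by functions that vanish for $h_i<1$. On these, $\int_0^\infty e^{s(l-H)}ds$ inverts $H-l$ for both growth conditions. If $l>d_i-c_i'$, then $-\int_0^\infty e^{s(H-l)}ds$ inverts $H-l$ on $B^i_{c'}$ and on $B^i_c$.

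Finally let $l=d_i-c_i'$, and suppose that $f\in B^i_{c'}$ and $(H-l)f\in B^i_c$. As $l>d_i-c_i$, there is an $f_1\in B^i_c$ with $(H-l)f_1=(H-l)f$. Then $f-f_1$ is homogeneous of degree $l$. Its weighted norm diverges logarithmically unless it is zero. So $f=f_1$.
\end{proof}

\begin{proposition}\label{prop:eigen}
The group $N_i(\Af)$ acts trivially on the cohomology sheaves of $(\Lscr_{c'}/\Lscr_c)_o$. These sheaves are annihilated by a product of factors $T_i-2^l$ with $l\in\ZZ$ and $d_i-c_i\le l\le d_i-c'_i$.
\end{proposition}

\begin{proof}
We may replace the complex by $\Dol(F)_o$. By Lemma \ref{lem:constant}, a germ of $F_o$ is represented by a function on $G(\RR)P_i(\Af)$ that is left invariant under $N_i(\Ad)L_i(\QQ)$. So $N_i(\Af)$ acts trivially, and
\[
(T_if)(g_\infty,p)=f(g_\infty,a_i(\tfrac12)p)=f(a_i(2)g_\infty,p).
\]
In other words, $T_i=e^{(\log2)H}$.

Let $W$ be the Weyl group of $\gf$ for a Cartan subalgebra of $\lf_i$. The element $H-d_i$ of $\Zf(\lf_i)$ is a root of $\prod_{w\in W}(x-wa_i)$. The coefficients of this polynomial are $W$-invariant, so they come from $\Zf(\gf)$. By \eqref{eq:CO}, applied to the stalks of $F$, the cohomology of $\Dol(F)$ is annihilated by
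\begin{equation}\label{eq:poly}
\prod_{w\in W}(H-l_w),\qquad l_w=d_i+\langle w\Lambda,a_i\rangle=\langle\rho+w\Lambda,a_i\rangle\in\ZZ .
\end{equation}
By Lemma \ref{lem:flow} we may omit the factors with $l_w$ outside the stated interval. To conclude, note that
\[
T_i-2^l=(H-l)\int_0^{\log2}2^le^{s(H-l)}\,ds,
\]
and that the integral is an endomorphism of $\Dol(F)$ commuting with $H$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of (i)]
Write $\Phi_I=\Phi_I^c$. We show that the natural maps
\[
\Lscr_c\longleftarrow W_c(Q\Lscr_c)\longrightarrow W_c(Q\Lscr_{-\infty})
\]
are quasi-isomorphisms. Together with \eqref{eq:zigzag} this gives the required isomorphism. All the maps involved are $\Ocal$-linear, equivariant, and compatible with change of $c$.

For the left map, we must show that $\Phi_IQ_I\Lscr_c$ is acyclic when $I$ contains some $i$. It is enough to show this for $\Phi_iQ_I\Lscr_c$. By Lemma \ref{lem:exact} and induction on $|I|$, we need only consider $\Phi_iQ_i\Lscr_{c[J]}$ with $i\notin J$. By Proposition \ref{prop:eigen}, the cohomology of $(Q_i\Lscr_{c[J]})_o$ is annihilated by a product of factors $T_i-2^l$ with $l\le d_i-c_i$. The inequality is strict, as $c_i\notin\ZZ$. So $\Phi_i$ inverts all these factors and kills the cohomology.

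For the right map, we change the entries of $c$ into $-\infty$ one at a time. So let $b$ and $b'$ differ only in that $b_i=c_i$ and $b'_i=-\infty$. Let $M_I$ be the cone of $Q_I\Lscr_b\to Q_I\Lscr_{b'}$. To see that $W_c(M)$ is acyclic, it suffices to show for $i\notin I$ that both maps
\[
\Phi_IM_I\to\Phi_IM_{I\cup\{i\}}\to\Phi_I\Phi_iM_{I\cup\{i\}}
\]
are quasi-isomorphisms. For the first this follows from Lemma \ref{lem:exact}, because $b[i]=b'[i]$. For the second, we show that $M_{I\cup\{i\}}\to\Phi_iM_{I\cup\{i\}}$ is a quasi-isomorphism. Lemma \ref{lem:exact} reduces this to the same statement for the complexes $\Lscr_{b'[J]}/\Lscr_{b[J]}$ with $J\subset I$. By Proposition \ref{prop:eigen}, on the cohomology of their fibres at $o$ the group $N_i(\Af)$ acts trivially, and $T_i$ satisfies a polynomial with roots $2^l$, $l\ge d_i-c_i$. So the factors that $\Phi_i$ inverts are already invertible, as required.

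Next we prove coherence. By \eqref{eq:zigzag} and Proposition \ref{prop:toroidal}, the $K$-invariants of the cohomology sheaves of $\Cscr_I$ are the coherent sheaves $R^q\pi_*(\Vcal^\can|_{Z_I})$. By Proposition \ref{prop:eigen} and Lemma \ref{lem:exact}, each $T_i$ with $i\in I$ satisfies a polynomial equation on the cohomology of $(\Cscr_I)_o$. Hence the localization map is surjective on cohomology. So at level $K$ the cohomology sheaves of $\Phi_I\Cscr_I$ are quasi-coherent quotients of the $R^q\pi_*(\Vcal^\can|_{Z_I})$. It follows that $\IC_c(\Vcal)$ has bounded coherent cohomology. The duality now follows from Observation \ref{obs}(a) and GAGA.
\end{proof}

\begin{proof}[Proof of (ii)]
By (i) and Observation \ref{obs}(b), it remains to show that a harmonic $L_2$-form $f$ has growth $\frac12$. We have $f\in\Dol(B_0(X^*))$. For $z\in\Zf(\gf)$ the form $zf-\chi_V(z)f$ is harmonic, and by \eqref{eq:CO} it is exact in this complex. So it vanishes, and $\Zf(\gf)$ acts by $\chi_V$ on the coefficients of $f$.

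Suppose we know that these coefficients lie in $B_{c'}$, where $c'\in\{0,\frac12\}^\Delta$ and $c'_i=0$. Let $c$ be obtained from $c'$ by putting $c_i=\frac12$. The images of the coefficients in $B_{c'}/B_c$ are annihilated by the product \eqref{eq:poly}. Since the $l_w$ are integers, Lemma \ref{lem:flow} shows that each of its factors is injective. So the coefficients lie in $B_c$. After $|\Delta|$ steps they lie in $B_{1/2}$.
\end{proof}

\begin{proof}[Proof of (iii) and of Corollary \ref{cor:galois}]
By (R), the cube $\Cscr$ can be formed over $k$, using marked coverings of the $k$-schemes $X^\Sigma$. Its extension of scalars maps quasi-isomorphically to the cube over $\CC$. The functors $\Phi_I^c$ involve only the action of $G(\Af)$, the labels and the rational numbers $2^l$. So they are defined over $k$. This gives models of the $\IC_c(\Vcal)$ and of the map $\IC^+\to\IC^-$, and then by (ii) a model of $\Hcal^q(\Vcal)$. For the same reason, $\sigma\in\Aut(\CC/E)$ carries $\IC^+(\Vcal)\to\IC^-(\Vcal)$ equivariantly to $\IC^+({}^\sigma\Vcal)\to\IC^-({}^\sigma\Vcal)$. This proves (iii).

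We saw in the proof of (ii) that the coefficients of a harmonic $L_2$-form are square integrable automorphic forms. Hence, as in \cite{Ha90},
\[
\varinjlim_K\Hcal^q(\Vcal)=\bigoplus_\pi m(\pi)\,H^q\Dol(\pi_\infty)\otimes\pi_f .
\]
The formula of the corollary compares the multiplicities of $\pi_f$ and ${}^\sigma\pi_f$ on the two sides of the bijection in (iii). At each level $\Hcal^q(\Vcal)$ has finite dimension. So a constituent $\pi_f$ has finitely many conjugates, and its field of rationality is a number field.
\end{proof}

\begin{proof}[Proof of (iv)]
By (i), $\Lscr_{\pm\eps}$ represents $\IC^\pm(\Vcal)$ for every $\eps\in(0,1)$. So it suffices to find $\eps$ such that, in the notation of \S\ref{sec:eigen}, $\Dol(F)$ is acyclic whenever $c,c'\in[-\eps,\eps]^\Delta$. By \eqref{eq:CO}, its cohomology is a module over the finite dimensional algebra $\Zf(\lf_i)/(\ker\chi_V)$. It is therefore enough to find, for each character $\xi$ of this algebra, an element of $\Zf(\lf_i)$ that is killed by $\xi$ and acts bijectively on $\Dol(F)$. If $\xi(H)\ne d_i$, then $H-\xi(H)$ will do, by Lemma \ref{lem:flow} and the integrality of $\xi(H)$. Assume from now on that $\xi(H)=d_i$.

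Write the real Lie algebra of $L_i$ as $\mf\oplus\RR H\oplus\mf^h$. Here $\mf\oplus\RR H$ is the linear part, $\mf$ has trace zero on $\operatorname{Lie}N_i$, and $\mf^h$ has a Cartan subalgebra that is compact modulo the center of $\gf$.

\emph{Step 1. There is a formally self-adjoint $z\in\Zf(\mf)$ with $\xi(z)\notin\RR$.}
Choose a maximally compact Cartan subalgebra of $\lf_i$, stable under a Cartan involution $\vartheta$, and a $\vartheta$-stable system of positive roots of $\lf_i$. Then $\xi$ is given by a parameter $\lambda\in W\Lambda$ that is dominant for $\lf_i$, and $\lambda(H)=0$. If the claim fails, then $\lambda|_\mf$ is conjugate to $-\bar\lambda|_\mf$ under the Weyl group of $\mf$. Since $\lambda$ is a rational weight, $-\bar\lambda|_\mf=\vartheta\lambda|_\mf$. Both $\lambda|_\mf$ and $\vartheta\lambda|_\mf$ are dominant, so they are equal. Thus $\lambda$ vanishes on the split part of the Cartan subalgebra of $[\gf,\gf]$.

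Consider a real factor of the $\QQ$-simple factor to which $i$ belongs. It has a compact Cartan subalgebra, whereas ours meets it in a noncompact one. Ours therefore has a real root in that factor, and $\lambda$ vanishes on the coroot. So $\Lambda$ is singular on every such factor, contrary to the hypothesis.

\emph{Step 2. An operator that is invertible without weights.}
Let $\omega$ be the Casimir element of $\mf$, take an integer $\nu>\deg z$, and put
\[
\Theta=\bigl((\omega-\xi(\omega))^*(\omega-\xi(\omega))\bigr)^\nu+(z-\xi(z))^*(z-\xi(z)).
\]
Then $\xi(\Theta)=0$. By the Iwasawa decomposition, a $\Vcal$-valued form on $Y_i/K_\infty K$ amounts to finitely many vector valued functions on $L_i(\QQ)\backslash L_i(\Ad)$. On their $L_2$-space the group generated by $\mf$ acts unitarily by right translation, and this induces the given action of $\Zf(\mf)$. The forms involve only finitely many types of a maximal compact subgroup of that group. On these types $\omega$, and hence $\Theta$, is elliptic along the orbits.

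So $\Theta$ is self-adjoint \cite{NS}, its domain is the Sobolev space of order $4\nu$ for the derivatives along $\mf$, and $\Theta\ge(\operatorname{Im}\xi(z))^2>0$. It thus maps that Sobolev space isomorphically onto $L_2$. Being central, $\Theta$ has an inverse that commutes with $L_i(\RR)^\circ$. This inverse then commutes with $\Box$, which acts through $\Zf(\gf)$ and hence through $\Zf(\lf_i)$.

\emph{Step 3. Small weights.}
We use the method of Combes and Thomas \cite{CT}. Let $v$ be one of the functions $h^{c'}$ and $h^{c'}+h^c$ on $Y_i$. For $0<\delta<1$ put $v_\delta=(v+\delta)/(1+\delta v)$, which is bounded above and below. The derivatives of $\log v_\delta$ are $O(\eps)$, uniformly in $\delta$. So $v_\delta\Theta v_\delta^{-1}-\Theta$ has norm $O(\eps)$ as an operator from the Sobolev space to $L_2$. For small $\eps$ we may let $\delta\to0$ and obtain
\[
\|v\,\Theta^{-1}f\|\le C\|vf\|
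\]
for all smooth forms $f$ with compact support. Such forms are dense in the Fr\'echet space $A(v)$ defined by the norms $\|v\,\Box^kf\|$, $k\ge0$. As $\Theta^{-1}$ commutes with $\Box$, it extends to an inverse of $\Theta$ on $A(v)$.

By Lemma \ref{lem:constant}, the space of global sections of $\Dol(F)$ is $A(h^{c'})/A(h^{c'}+h^c)$. So $\Theta$ is bijective on global sections. Finally, $\Theta$ commutes with multiplication by the functions $\varphi\circ p_i$, which are invariant under $\mf$. On sheaves of modules over the smooth functions of $X^*$, the functor of global sections is exact and faithful. Hence $\Theta$ is bijective on the sheaves $\Dol(F)$.
\end{proof}

\begin{remark}
The modular curve shows why two complexes are needed. There $d_1=1$, and $T_1$ acts by $2^k$ on the fibre at a cusp of the bundle $\Vcal$ of weight $k$. So $\IC_c(\Vcal)$ is $\Vcal^\can$ if $k<1-c$ and $\Vcal^{\mathrm{sub}}$ if $k>1-c$. For $k\ne1$ we get $\IC^+\cong\IC^-$. For $k=1$ the two differ. In that case the continuous spectrum of $\Box$ reaches $0$, so $H^1(X^*,\Lscr_0)$ has infinite dimension and $\Lscr_0$ does not have coherent cohomology. The hypothesis in (iv) therefore cannot be dropped.
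\end{remark}

\begin{remark}
Corollary \ref{cor:galois} concerns the discrete spectrum as a whole. We do not claim that $\sigma$ preserves cuspidality or the archimedean component.
\end{remark}

\end{document}
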